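# The Eyring–Kramers law for the spectral gap of the $\Phi^4_2$ and $\Phi^4_3$ models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brooks and Di Gesù proved an Eyring–Kramers formula for the spectral gap of the stochastic Allen–Cahn equation on a small one-dimensional torus. We prove it, with the same relative error $O(h)$, for the renormalised equations in dimensions two and three. We also obtain sharp asymptotics on tori of every size, without nondegeneracy assumptions, and show that the logarithmic Sobolev constant has the same asymptotics as the gap.

## 1. Introduction

### 1.1 The model

Fix $d\in\{1,2,3\}$ and $L>0$. Let $\Lambda$ be the periodic $d$-dimensional lattice of side $L$ and mesh $L/N$, with $N$ a power of two. Integrals over $\Lambda$ are Riemann sums. The inner product $(\cdot,\cdot)$, the norm $\|\cdot\|$ and gradients of functionals refer to $L^2(\Lambda)$.

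Let $\Delta$ be the lattice Laplacian and $A=1-\Delta$. Let $\kappa_k$ be the eigenvalue of $-\Delta$ at frequency $k\in\frac{2\pi}L\mathbb Z^d$ in the Brillouin zone, and $G^0_m$ the kernel of $(m^2-\Delta)^{-1}$. Put
$$c_1=G_1^0(0),\qquad c_2=\int (G^0_1)^3,\qquad r=-3h(c_1+\theta)+6h^2c_2 .$$
This is the usual counterterm, with an arbitrary finite part $\theta\in\mathbb R$. Define
$$S(\phi)=\tfrac12(\phi,-\Delta\phi)+\int\big(\tfrac14\phi^4-\tfrac12\phi^2\big),\qquad \mu(d\phi)\propto e^{-(S(\phi)+r\|\phi\|^2/2)/h}d\phi .$$
The form $\mathcal E(f)=h\,\mu(|\nabla f|^2)$ is the Dirichlet form of
$$\partial_t\phi=\Delta\phi+(1-r)\phi-\phi^3+\sqrt{2h}\,\xi,$$
where $\xi$ is space-time white noise. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be its min–max values, and $\gamma$ the best constant in $\gamma\operatorname{Ent}_\mu f^2\le2\mathcal E(f)$.

By $N=\infty$ we mean that $\mu$ is any limit point of the lattice measures, that is, a continuum $\Phi^4_d$ measure [BFS, GH]. As in [BDG1], $\lambda_j$ and $\gamma$ are then defined through cylinder functions, here $C_b^\infty$ functions of finitely many Fourier coefficients. Functional inequalities that are uniform in $N$, including lower bounds on $\lambda_j$, pass to $N=\infty$ by weak convergence.

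All statements hold for $h\le h_0$ and $N\ge N_0$. Constants never depend on $h$ or $N$, and are uniform for bounded $\theta$.

### 1.2 Previous results

For $d=1$, $L<2\pi$ and $r=0$, Brooks and Di Gesù [BDG1], building on [DLP], proved $\lambda_2\ge c$ and the Eyring–Kramers formula for $\lambda_1$ with relative error $O(h)$.

The most general result I know for the gap is their recent paper [BDG2]. It treats regular perturbations of a Gaussian measure, including one-dimensional Allen–Cahn and Cahn–Hilliard equations. Its formula has error $O(h^{1/2})$ and requires all critical points to be nondegenerate. The renormalised models are not covered; the $\Phi^4_3$ measure is even singular with respect to the free field.

Mean transition times are known for $d=1$ [Ba, BG], and for $d=2$, $L<2\pi$ [BDW, TW]. Barashkov and Laarne [BL] computed the static transition-state integral for $d=2,3$, $L<2\pi$, and noted that the three-dimensional analogue of [BDW] was open. Other static low-temperature results are in [GST, KM]. Bauerschmidt and Dagallier [BD] proved a log-Sobolev inequality for $d=2,3$ uniformly in $N$, without sharp low-temperature asymptotics.

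### 1.3 New results

**Theorem 1.** Let $d\le3$ and $L<2\pi$. Uniformly in $N_0\le N\le\infty$,
$$\lambda_1=p_N\,e^{-L^d/4h}\,(1+O(h)),\qquad p_N=\frac{e^{-3\theta L^d/2}}{\pi}\prod_k\left(\frac{\kappa_k+2}{|\kappa_k-1|}\,e^{-3/(\kappa_k+1)}\right)^{1/2},$$
where $\kappa_k=|k|^2$ if $N=\infty$.

The factors are $1+O(|k|^{-4})$, so $p_N\to p_\infty\in(0,\infty)$. For $d=1$, the bounded choice $\theta=2hc_2-c_1$ gives $r=0$ and recovers the main theorem of [BDG1].

**Theorem 2.** Let $d\le3$ and let $L>0$ be arbitrary. Uniformly in $N_0\le N\le\infty$,
$$\lambda_2\ge c,\qquad \lambda_1^{-1}\le\gamma^{-1}\le\lambda_1^{-1}+C/h .$$

In the next theorem $S$ is the continuum functional. Among its critical points other than $\pm1$, let $\mathcal S$ be the set of those of least energy, and put $\Gamma=S|_{\mathcal S}-S(1)$. When $M-A$ is bounded, let $\mathcal D(M)=\det_2(MA^{-1})$ be the Carleman–Fredholm determinant.

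**Theorem 3.** Let $d\le3$, $L>0$ and $N=\infty$. There are $p>0$, $\alpha\in\mathbb Q$ and an integer $l\ge0$ such that, as $h\to0$,
$$\lambda_1\sim\gamma\sim p\,h^{-\alpha}|\log h|^l\,e^{-\Gamma/h}.$$
If $\mathcal S$ is a $j$-dimensional manifold with $\ker S''(\phi)=T_\phi\mathcal S$, then $\alpha=j/2$, $l=0$, and
$$p=\frac1{\pi(2\pi)^{j/2}}\int_{\mathcal S}\omega(\phi)\left(\frac{\mathcal D(S''(1))}{|\mathcal D'(S''(\phi))|}\right)^{1/2}e^{\frac32\theta(\|\phi\|^2-L^d)}\,d\phi .$$
Here $-\omega(\phi)$ is the lowest eigenvalue of $S''(\phi)$, $\mathcal D'(M)=\lim_{t\to0}t^{-j}\mathcal D(M+t)$, and $d\phi$ is the volume induced by $L^2$.

The first assertion is unconditional. I do not identify $\mathcal S$ for $d\ge2$ and $L>2\pi$.

### 1.4 Method

We condition on a noisy observation of finitely many Fourier modes. Section 2 proves a nearly optimal log-Sobolev inequality for the conditional measures. It uses Gaussian mixtures as in [BB, CE] and correlation inequalities as in [BD]. The new step is Lemma 6, which turns a pointwise covariance bound into an operator bound that distinguishes frequencies. Section 3 proves a low-temperature expansion uniformly in $N$. Sections 4–6 treat the remaining finite-dimensional problem. In the proofs $N$ is finite unless stated otherwise.

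## 2. A uniform log-Sobolev inequality

For a measure $\nu$ on $\mathbb R^\Lambda$, its *tilts* are $\nu^z\propto e^{(z,\phi)/h}\nu$, and $\Sigma^z=h^{-1}\operatorname{Cov}(\nu^z)$. We say that $\nu$ satisfies LS$(\beta)$ if $\beta\operatorname{Ent}_\nu f^2\le2h\,\nu(|\nabla f|^2)$. This implies $\beta\operatorname{Var}_\nu f\le h\,\nu(|\nabla f|^2)$.

For $m\ge1$ let $\nu_m\propto e^{-(m^2+1)\|\phi\|^2/2h}\mu$ and $G_m(x)=h^{-1}\nu_m(\phi_0\phi_x)$. We use two known inequalities.

*The Ding–Song–Sun inequality* ([DSS]; see [BD, §2] for $\phi^4$). For every tilt of $\nu_m$,
$$0\le\Sigma^z(x,x')\le G_m(x-x').\tag{1}$$

*The skeleton inequalities* ([BFS]; [BD, §4]). On a periodic lattice of any mesh, let $G$ be the two-point function for the action $\frac12(\varphi,A\varphi)+\int(\frac\lambda4\varphi^4+\frac\varrho2\varphi^2)$, and let $G^0=G^0_1$. Then
$$-54\lambda^3G^0*[G\cdot(G^2*G^2)]*G\le G-G^0+(3\lambda G(0)+\varrho)\,G^0*G-6\lambda^2G^0*G^3*G\le0.\tag{2}$$

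The following is a version of the estimates in [BFS, BD].

**Lemma 4.** Uniformly in $m\ge1$, $\|G_m-G_m^0\|_{L^1}\le Chm^{-3}$ and $\|G_m-G_m^0\|_{L^\infty}\le Ch$.

*Proof.* Set $\varphi(mx)=m^{1-d/2}h^{-1/2}\phi(x)$. This gives the setting of (2) on a torus of side $mL$, with
$$\lambda=hm^{d-4},\qquad \varrho=-3\lambda G^0(0)+6\lambda^2\int(G^0)^3+\varrho' .$$
Since $0\le G_1^0-G_m^0\le Cm$ before rescaling, we have $|\varrho'|\le Ch/m$.

The standard lattice heat kernel bounds give, uniformly in the mesh and in $m$,

- $\|G^0\|_{L^p}\le C_p$ for $p<3$, and $G^0(x)\le C(1+|x|^{-1})$;
- $\|G^0(\cdot-x)-G^0\|_{L^p}\le C\min(1,|x|)^{1/4}$ for $p=1,2$.

Hence $G^0*\big((G^0)^3-\delta_0\int(G^0)^3\big)$ is bounded in $L^1\cap L^2$.

Let $e=\|G-G^0\|_{L^1}+\|G-G^0\|_{L^\infty}$. If $e\le1$, then $\|G^3-(G^0)^3\|_{L^1}\le C$, and $\|G\cdot(G^2*G^2)\|_{L^1}\le\|G\|_{L^{5/2}}^5\le C$ by Young's inequality. So $e\le1$ and (2) imply $e\le C(\lambda+|\varrho'|)\le Ch/m$. As $e$ is continuous in $h$ and vanishes at $h=0$, this bound holds for all $h\le h_0$. Now undo the scaling. ∎

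**Lemma 5.** Suppose all tilts of $\nu$ satisfy $\Sigma^z\le\sigma$. Then
$$\big|\nabla_z\sqrt{\nu^z(f^2)}\big|^2\le\frac\sigma{2h}\operatorname{Ent}_{\nu^z}f^2.\tag{3}$$
Suppose also that all tilts satisfy LS$(\beta)$, and that $D>0$ is an operator with $D^{-1}-\Sigma^z\ge\delta>0$ for all $z$. Then all tilts of the measure proportional to $e^{(\phi,D\phi)/2h}\nu$ satisfy LS$\big(\beta/(1+\sigma/\delta)\big)$.

*Proof.* The bound on all tilts makes each unit linear functional subgaussian with variance $h\sigma$. The entropy inequality then gives
$$|\operatorname{Cov}_{\nu^z}(f^2,\phi)|^2\le2h\sigma\,\nu^z(f^2)\operatorname{Ent}_{\nu^z}f^2,$$
which is (3).

The tilt by $J$ of the new measure equals $\int\nu^z\,q(dz)$, where
$$q(dz)\propto e^{-(z-J,D^{-1}(z-J))/2h}\,\nu(e^{(z,\phi)/h})\,dz .$$
The Hessian of $-h\log q$ is $D^{-1}-\Sigma^z$, so $q$ satisfies LS$(\delta)$ by Bakry–Émery. By (3), the entropy of $f^2$ under the mixture is
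$$q(\operatorname{Ent}_{\nu^z}f^2)+\operatorname{Ent}_q\nu^z(f^2)\le(1+\sigma/\delta)\,q(\operatorname{Ent}_{\nu^z}f^2).\qquad∎$$

Let $\beta(m)$ be the best constant valid for all tilts of $\nu_m$. By (1) and Lemma 4, these tilts satisfy $\Sigma^z\le m^{-2}(1+Ch/m)$. Lemma 5 with $\nu=\nu_{\sqrt2m}$ and $D=m^2$ gives $\beta(m)\ge\frac12(1-Ch/m)\beta(\sqrt2m)$. At fixed $N$, Bakry–Émery gives $\liminf_{m\to\infty}\beta(m)/m^2\ge1$. Iterating,
$$\beta(m)\ge(1-Ch)m^2.\tag{4}$$

Fix $a\ge2$. Let $P$ be the projection onto the space $E$ of real trigonometric polynomials with frequencies $|k|^2\le a-1$. The Euclidean space $E$ does not depend on $N$. Choose $a'$ with
$$a-1<a'<\min\big(a,\ \min\{|k|^2:|k|^2>a-1\}\big).$$
Define
$$\mathcal Q_m(f)=\Big(f,\frac{-m^2\Delta}{m^2-\Delta}f\Big),\qquad\text{so that}\qquad (f,G_m^0*f)=m^{-2}\|f\|^2-m^{-4}\mathcal Q_m(f).$$

**Lemma 6.** For all large $m$ and $N$, and all $f$ with positive and negative parts $f_\pm$,
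$$\mathcal Q_m(f_+)+\mathcal Q_m(f_-)+a\|Pf\|^2\ge a'\|f\|^2 .$$

*Proof.* Otherwise there are counterexamples $f_n$ with $\|f_n\|=1$ and $m_n,N_n\to\infty$. The symbol of $\mathcal Q_m$ is at least $c\min(|k|^2,m^2)$. So the piecewise constant extensions of $(f_n)_\pm$ are precompact in $L^2$ of the torus. Along a subsequence they converge to $f_\pm$, for some $f$ with $\|f\|=1$.

By Fatou's lemma in Fourier space, $f_\pm\in H^1$ and
$$(f_+,-\Delta f_+)+(f_-,-\Delta f_-)+a\|Pf\|^2\le a'.$$
In the continuum the first two terms add up to $(f,-\Delta f)$. This contradicts the choice of $a'$. ∎

**Proposition 7.** Let $\pi\propto e^{-a\|P\phi\|^2/2h}\mu$.

(i) All tilts of $\pi$ satisfy LS$(\gamma_a)$, for a constant $\gamma_a>a-2$.

(ii) For $6/5<p\le2$, all tilts of $\pi$ and of $\nu_1$ satisfy $\operatorname{Var}\,(f,\phi)\le C_p\,h\|f\|_{L^p}^2$.

*Proof.* Apply Lemma 5 with $\nu=\nu_m$ and $D=m^2+1-aP$, for a large fixed $m$. Both inequalities in (1) together give
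$$(f,\Sigma^zf)\le(f_+,G_m*f_+)+(f_-,G_m*f_-).$$
Also $D^{-1}\ge m^{-2}-m^{-4}(1-aP)$. Lemmas 4 and 6 therefore yield
$$D^{-1}-\Sigma^z\ge m^{-4}(a'-1-Chm).$$
By (4), the constant from Lemma 5 is at least $(m^{-2}+(a'-1)^{-1})^{-1}-O(h)$. For large $m$ and small $h$ this exceeds $a-2$, proving (i).

By (1), Lemma 4 and Young's inequality, $(f,\Sigma^zf)\le C\|f\|_{L^p}^2$. This proves (ii) for $\nu_m$. For $\pi$, the mixture adds the $q$-variance of $z\mapsto\nu_m^z((f,\phi))$. This is at most $Ch\,q(\|\Sigma^zf\|^2)\le Ch\,q((f,\Sigma^zf))$. ∎

## 3. A uniform low-temperature expansion

Let $Q$ be either $aP$ or $2\,\mathrm{Id}$, and let $J$ range over a bounded subset of $E$. In this section $\phi$ has law proportional to $e^{((J,\phi)-(\phi,Q\phi)/2)/h}\mu$. This law is $\pi^J$ or $\nu_1^J$.

Let $b$ minimise the uniformly convex function $S(\phi)+\frac12(\phi,Q\phi)-(J,\phi)$. By $H^1\subset L^6$ and elliptic regularity, all discrete derivatives of $b$ are bounded uniformly in $N$. Put
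$$g=\sqrt h,\qquad\psi=(\phi-b)/g,\qquad B=Q-2+3b^2,\qquad H=A+B\ge cA,\qquad\mathcal L=\partial_t+A .$$
The law of $\psi$ is reversible for
$$\mathcal L\psi=-B\psi-3gb\psi^2-g^2\psi^3+\big(3g(c_1+\theta)-6g^3c_2\big)(b+g\psi)+\sqrt2\,\xi.\tag{5}$$

### 3.1 Standard estimates

Write $\|\cdot\|_\alpha$ for the norm of the lattice Besov space $B^\alpha_{\infty,\infty}$. Write $uv=u\prec v+u\circ v+v\prec u$ for Bony's decomposition, and $\operatorname{com}(f,u,v)=(f\prec u)\circ v-f(u\circ v)$. The following hold uniformly in $N$ [MP; GH, Appendix A]:

- $\|u\prec v\|_\beta\lesssim\|u\|_{L^\infty}\|v\|_\beta$, and $\|u\prec v\|_{\alpha+\beta}\lesssim\|u\|_\alpha\|v\|_\beta$ if $\alpha<0$.
- $\|u\circ v\|_{\alpha+\beta}\lesssim\|u\|_\alpha\|v\|_\beta$ if $\alpha+\beta>0$.
- $\|\operatorname{com}(f,u,v)\|_{\beta+\beta'}\lesssim\|f\|_\alpha\|u\|_\beta\|v\|_{\beta'}$ if $\alpha<1$ and $\beta+\beta'<0<\alpha+\beta+\beta'$.
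- $\|e^{-tA}u\|_{\alpha+\beta}\lesssim t^{-\beta/2}\|u\|_\alpha$ for $\beta\ge0$, and a discrete derivative $\partial_e$ costs one unit of regularity.

Let $X$ be the stationary solution of $\mathcal LX=\sqrt2\xi$. Put $X_2=X^2-c_1$ and $X_3=X^3-3c_1X$. Let $K$ and $Y$ be the stationary solutions of $\mathcal LK=X_2$ and $\mathcal LY=X_3$.

Fix $\eta=1/100$ and $s=\frac12+\eta$. Let $\Xi_0$ be the sum of $1+\|Y\|_{C^{1/8}([0,1];L^\infty)}$ and the suprema over $t\in[0,1]$ of
$$\|X\|_{-s},\quad\|X_2\|_{-1-\eta},\quad\|K\|_{1-\eta},\quad\|Y\|_{1/2-\eta},$$
$$\|X\circ Y\|_{-\eta},\quad\|K\circ X_2-\tfrac23c_2\|_{-\eta},\quad\|Y\circ X_2-2c_2X\|_{-s}.$$
*All moments of $\Xi_0$ are bounded uniformly in $N$.* These are the standard bounds on the $\Phi^4_3$ diagrams [CC, MWX]; for lattice versions see [ZZ, GH]. We recall the computation, to fix the constants. The sums for $d<3$ are dominated by those for $d=3$.

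Write $A_k=1+\kappa_k\asymp\langle k\rangle^2$. The $k$-th Fourier coefficients of $X,X_2,K,Y$ have variances $\lesssim\langle k\rangle^{-2},\langle k\rangle^{-1},\langle k\rangle^{-5},\langle k\rangle^{-4}$. Resonant convolution gives the variance bounds $\langle k\rangle^{-3},\langle k\rangle^{-3},\langle k\rangle^{-2}$ for the top chaos of the three products.

A single contraction produces a kernel of total mass
$$\lesssim\sum_{l:\langle p+l\rangle\gtrsim\langle k\rangle}A_l^{-1}(A_l+A_{p+l})^{-1}\lesssim(\langle k\rangle+\langle p\rangle)^{-1},$$
where $p$ is the uncontracted frequency entering $\mathcal L^{-1}$. This gives the same three bounds.

Double contractions produce the sum
$$L^{-2d}\sum_{l=l_1+l_2}\big[A_{l_1}A_{l_2}(A_l+A_{l_1}+A_{l_2})\big]^{-1}=c_2/3,$$
with multiplicity $2$ in $K\circ X_2$ and $6$ in $Y\circ X_2$. In the latter, subtracting $2c_2X$ gains a factor $\min(1,\langle k\rangle/\langle l\rangle)$ in each summand, and leaves variance $\lesssim\langle k\rangle^{-2}\log^2(1+\langle k\rangle)$. Time increments cost small powers of the frequencies. Hypercontractivity and Kolmogorov's criterion conclude.

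### 3.2 Analyticity in $g$

**Lemma 8.** There is a deterministic $T\in(0,1]$ with the following property. Let $\Xi=\Xi_0+\|\psi_0\|_{-s}$. For complex $g$ with $|g|\le c\,\Xi^{-3}$, the solution of (5) exists on $[0,T]$, is holomorphic in $g$, and satisfies $\|\psi_t\|_{-s}\le C\Xi$.

*Proof.* The difference $v=\psi-X$ solves an ODE that is polynomial in $(v,g)$, so an a priori bound suffices. We use a variant of the paracontrolled ansatz of [CC]. Put $u=v+g^2Y$ and $f=b+gv$. Expanding (5) gives
$$\mathcal Lu=-B(X+u)-3g\,f\prec X_2+gR,$$
$$\begin{aligned}R={}&-3X_2\prec f-3\big[f\circ X_2+2g^2c_2(f+gX)\big]-3X(2bv+gv^2)\\&-v^2(3b+gv)+3\theta(f+gX)+gBY .\end{aligned}$$

Let $Z$ solve $\mathcal LZ=(\partial_tY)\prec K$ with $Z_0=0$. With $\Theta_\tau=(Y_\tau-Y_t)\prec K_\tau$, integration by parts in time gives
$$Z_t=-e^{-tA}\Theta_0-\int_0^te^{-(t-\tau)A}\big[A\Theta_\tau+(Y_\tau-Y_t)\prec(X_2-AK)_\tau\big]d\tau .$$
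The bracket has $\|\cdot\|_{-1-\eta}$ norm $\lesssim(t-\tau)^{1/8}\Xi^2$, and $\|\Theta_0\|_{1-\eta}\lesssim t^{1/8}\Xi^2$. Hence $\|Z_t\|_{1+2\eta}\lesssim\Xi^2$.

Set $w=u+3g\,f\prec K+3g^4Z$. The lattice Leibniz rule, with $e$ running over the $2d$ directions, gives $\mathcal Lw=-B(X+u)+gR'$, where
$$R'=R+3(g\,\partial_tu-\Delta f)\prec K-3\sum_e\partial_ef\prec\partial_eK .$$
The square bracket in $R$ equals
$$(b+gw-3g^5Z)\circ X_2-g^3(Y\circ X_2-2c_2X)-3g^2\big[\operatorname{com}(f,K,X_2)+f\,(K\circ X_2-\tfrac23c_2)\big].$$
In $Xv$ and $Xv^2$ we substitute $v=u-g^2Y$. We have $\|XY\|_{-s}+\|XY^2\|_{-s}\lesssim\Xi^3$, because
$$Y^2\circ X=2Y(Y\circ X)+2\operatorname{com}(Y,Y,X)+(Y\circ Y)\circ X.$$

Define
$$\mathcal N(t)=\sup_{\tau\le t}\Big[\|u_\tau\|_{-s}+\tau^{4/5}\big(\|u_\tau\|_{1-\eta}+\|w_\tau\|_{1+2\eta}\big)\Big],\qquad\Pi=\Xi+\mathcal N(t).$$
Interpolation gives $\|u_\tau\|_{L^\infty}\lesssim\tau^{-0.28}\Pi$ and $\|u_\tau\|_{1/2+2\eta}\lesssim\tau^{-0.55}\Pi$. In particular $\|f_\tau\|_{1/2-\eta}\lesssim\tau^{-0.55}\Pi$. Applying §3.1 term by term, for $|g|\le1$ and $\tau\le t\le1$,
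$$\|R\|_{-1/2-2\eta}+\|\partial_\tau u\|_{-1-\eta}\lesssim\tau^{-0.9}\Pi^3,\qquad\|R'\|_{-1/2-2\eta}\lesssim\tau^{-0.9}\Pi^4,$$
$$\|u-w\|_{-s}+\tau^{4/5}\|u-w\|_{1-\eta}\lesssim|g|\Pi^2 .$$
Smoothing from regularity $-\frac12-2\eta$ to $1+2\eta$ costs $(t-\tau)^{-0.77}$. Duhamel's formula for $w$ therefore gives
$$\mathcal N(t)\le C\Xi+Ct\,\mathcal N(t)+C|g|(\Xi+\mathcal N(t))^4 .$$
Choose $T$ with $CT\le\frac12$. Since $\mathcal N$ is continuous and $\mathcal N(0)\le C\Xi$, we get $\mathcal N(T)\le C'\Xi$ whenever $|g|\le c\,\Xi^{-3}$. ∎

### 3.3 Expansion of the measure

For a polynomial $F$ on $\mathbb R^\Lambda$ let $[F]=\sup\{|F(\psi)|:\|\psi\|_{-s}\le1\}$. Constants may depend on the degree of $F$.

**Proposition 9.** There are linear functionals $\alpha_j$, independent of $g$, with $|\alpha_j(F)|\le C_j[F]$, such that for every $k$
$$\mathbb EF(\psi)=\sum_{j<k}g^j\alpha_j(F)+O(g^k[F]).$$
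The functional $\alpha_0$ is the centred Gaussian expectation with covariance $H^{-1}$.

*Proof.* Proposition 7(ii) holds for all tilts, so $(f,\psi-\mathbb E\psi)$ is subgaussian with variance $C\|f\|_{L^p}^2$. For the kernel of the $j$-th Littlewood–Paley block and $p$ near $6/5$, this variance is at most $C2^{j(1+\eta)}$. Hence $\|\psi-\mathbb E\psi\|_{-s}$ has bounded moments. Assume for now that
$$\|\mathbb E\psi\|_{-s}\le1.\tag{6}$$

Start (5) in equilibrium, independently of the noise. Then $\Xi$ has bounded moments. By Lemma 8 and Cauchy's estimates, for $t\le T$ the Taylor coefficients $F_j$ of $g\mapsto F(\psi_t)$ at $0$ satisfy $|F_j|\le C_j[F]\,\Xi^{\deg F+3j}$. Moreover
$$\Big\|F(\psi_t)-\sum_{j<k}g^jF_j\Big\|_{L^2(\mathbb P)}\le Cg^k[F].\tag{7}$$
On the event $2g\le c\,\Xi^{-3}$ this is Taylor's theorem. On the complement, use $1\le(2g\Xi^3/c)^k$ and the fact that $\psi_t$ has the law of $\psi_0$.

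Differentiating (5) in $g$ shows that $F_j$ is a polynomial in $\psi_0$ of degree at most $\deg F+j$. Let $\mathsf T_j^tF$ be its average over the noise, and $\mathsf T_j=\mathsf T_j^T$. Then $[\mathsf T_j^tF]\le C_j[F]$. Stationarity and (7) give
$$\mathbb E(F-\mathsf T_0F)=\sum_{1\le j<k}g^j\,\mathbb E\,\mathsf T_jF+O(g^k[F]).\tag{8}$$

Here $\mathsf T_0^t$ is the Ornstein–Uhlenbeck semigroup with drift $-H$. By Duhamel's formula $e^{-tH}$ has the same short-time smoothing as $e^{-tA}$, and $H\ge c$ on $L^2$. So $e^{-tH}$ decays exponentially in $\|\cdot\|_{-s}$. Since $H^{-1}\le CA^{-1}$, the invariant Gaussian has bounded moments in this norm. Therefore $[\mathsf T_0^nF-\alpha_0(F)]\le Ce^{-cn}[F]$.

Apply (8) to $\tilde F=\sum_{n\ge0}(\mathsf T_0^nF-\alpha_0(F))$. This gives
$$\mathbb EF=\alpha_0(F)+\sum_{1\le j<k}g^j\,\mathbb E\,\mathsf T_j\tilde F+O(g^k[F]),$$
and induction on $k$ proves the expansion under (6).

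For linear $F$, the expansion improves (6) to $\|\mathbb E\psi\|_{-s}\le Cg\le\frac12$. The quantity $\|\mathbb E\psi\|_{-s}$ is continuous in $J$ and vanishes at $J=0$ by symmetry. Continuity along the segment from $0$ to $J$ proves (6). ∎

## 4. Reduction to finite dimensions

Let $\phi\sim\mu$, and let $y$ be $P\phi$ plus an independent centred Gaussian vector in $E$ of covariance $h/a$. Given $y$, the law of $\phi$ is $\mu_y:=\pi^{ay}$. The density of $y$ is $\rho(y)=\rho(0)e^{-U(y)/h}$, where
$$U(y)=\tfrac a2|y|^2-W(y),\qquad W(y)=h\log\pi\big(e^{a(y,\phi)/h}\big).$$
By Proposition 7, $|U''|\le C$ on $E$.

Write $\mathcal E_\rho(F)=h\,\rho(|\nabla F|^2)$ and $\bar f(y)=\mu_y(f)$. Since $\nabla\bar f=\frac ah\operatorname{Cov}_{\mu_y}(f,P\phi)$, the Poincaré inequality for $\mu_y$ gives
$$\mu(f^2)\le\gamma_a^{-1}\mathcal E(f)+\rho(\bar f^2),\qquad\mathcal E_\rho(\bar f)\le(a/\gamma_a)^2\,\mathcal E(f).\tag{9}$$
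Conversely, for $f(\phi)=\mathbb E[F(y)\mid\phi]$, Jensen's inequality and the Gaussian Poincaré inequality give
$$\mathcal E(f)\le\mathcal E_\rho(F),\qquad\operatorname{Var}_\mu f\ge\operatorname{Var}_\rho F-a^{-1}\mathcal E_\rho(F).\tag{10}$$

### 4.1 The effective potential

Let $b_y$ and $H_y$ be $b$ and $H$ for $Q=aP$ and $J=ay$. Define
$$U_0(y)=\min_\phi\big[S(\phi)+\tfrac a2|P\phi-y|^2\big],\qquad U_1(y)=\tfrac12\log\frac{\mathcal D(H_y)}{\mathcal D(H_0)}-\tfrac32\theta\|b_y\|^2 .$$

**Lemma 10.** On every ball and in every $C^n$ norm, $U=U_0+hU_1+O(h^2)$. In the same norms, $U_0$ and $U_1$ converge as $N\to\infty$ to their continuum versions $U_0^\infty$ and $U_1^\infty$.

*Proof.* At fixed $N$ the expansion is Laplace's method, together with $\operatorname{tr}(3b^2A^{-1})=3c_1\|b\|^2$. We have $\nabla W=aP(b_y+g\mathbb E\psi)$, and for $n\ge2$ the $n$-th derivatives of $W$ are $a^ng^{2-n}$ times cumulants of $P\psi$. By Proposition 9 they have expansions in powers of $g$, with coefficients and remainders bounded uniformly in $N$. By uniqueness, these are the fixed-$N$ expansions. All three functions vanish at $0$, so the first claim follows, together with uniform $C^n$ bounds on $U_0$ and $U_1$.

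By compactness and strict convexity, $b_y$ converges smoothly to the continuum minimiser. In the Fourier basis, $(H_y-A)A^{-1}$ converges in Hilbert–Schmidt norm, since $\sum\langle k\rangle^{-4}<\infty$. This gives pointwise convergence of $U_0$ and $U_1$, and the uniform bounds upgrade it. ∎

**Lemma 11.** There is $R$ such that $U(y)\ge0$ and $(y,\nabla U(y))\ge|y|^2$ for $|y|\ge R$.

*Proof.* We use the classical mean-field bound derived from the GHS inequality (Newman; Tasaki–Hara). The Griffiths and GHS inequalities hold for $\phi^4$ measures by [SG].

For a constant field $j\ge0$, let $M(u,j)$ be the mean of $\phi_0$ under the measure proportional to $e^{(j\int\phi-(u+1)\|\phi\|^2/2)/h}\mu$. GHS says that third cumulants are nonpositive. So $M$ is concave in $j$, and $\partial_uM\ge-M\partial_jM$.

Put $M_0=M(-1,j)$ and $n(t)=M(t-1,j+tM_0)$. Then $n'\ge(M_0-n)\partial_jM$ and $n(0)=M_0$. By Gronwall's lemma, $M_0\le n(2)=M(1,j+2M_0)$.

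Fix $\varepsilon\le\frac14$ and take $j_0$ large. Proposition 9 with $Q=2$ gives $M(1,j_0)\le j_0^{1/3}+1\le\varepsilon j_0$. Monotonicity and concavity give $M(1,j)\le\varepsilon(j+j_0)$ for all $j\ge0$. Hence $M(-1,j)\le2\varepsilon(j+j_0)$. By Griffiths' first inequality, for every $J$,
$$h\log\mu(e^{(J,\phi)/h})\le L^d\int_0^{\|J\|_{L^\infty}}M(-1,j)\,dj\le\varepsilon L^d(\|J\|_{L^\infty}+j_0)^2 .$$

In particular $\mu(|P\phi|^2)\le C$, so $d\pi/d\mu\le e^{C/h}$ by Jensen's inequality. For small $\varepsilon$ we get $0\le W(y)\le|y|^2/8+C$. By convexity, $(y,\nabla W(y))\le W(2y)\le|y|^2/2+C$. Both claims follow. ∎

Let $V=U_0^\infty-S(1)$ and $y_*=P1$. The function $V$ is even, nonnegative and coercive, and it is real analytic by the implicit function theorem. The map $\phi\mapsto P\phi$ is a bijection from the critical points of the continuum $S$ onto those of $V$. At such points $V(P\phi)=S(\phi)-S(1)$ and
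$$V''=a-a^2PH^{-1}P,\qquad(\zeta,V''\zeta)=\min_v\big[(v,S''(\phi)v)+a|Pv-\zeta|^2\big].\tag{11}$$

Thus $V''(\pm y_*)>0$. At every other critical point $V''$ has a negative eigenvalue, by the following argument of Casten–Holland and Matano. If $V''\ge0$, then $S''(\phi)\ge0$ by (11). Each $\partial_i\phi$ lies in $\ker S''(\phi)$ and has mean zero. Since a ground state has one sign, $\partial_i\phi=0$. So $\phi$ is a stable constant, that is, $\pm1$.

### 4.2 Proof of Theorem 2

Let $B_\pm$ be small balls of equal radius about $\pm y_*$, and let $F_\pm$ be the $\rho$-average of $F$ over $B_\pm$. We claim that
$$\rho(F^2)\le C\big(\mathcal E_\rho(F)+F_+^2+F_-^2\big).\tag{12}$$

For $G=F\sqrt\rho$ and a unit vector $v$,
$$h\,\rho((\partial_vF)^2)=h\int(\partial_vG)^2+\int\Big[\frac{(\partial_vU)^2}{4h}-\frac{\partial_v^2U}2\Big]G^2.\tag{13}$$
By Lemmas 10 and 11, $E$ has a fixed finite open cover by sets of three kinds:

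- the balls $B_\pm$, on which $U''\ge c$;
- sets on which $|\nabla U|\ge c$, one of them being $\{|y|>R\}$;
- sets on which $\partial_v^2U\le-c$ for a fixed $v$.

By (13), $\mathcal E_\rho(F)\ge c\,\rho(F^2)$ for $F$ supported in a set of the last two kinds. The IMS localisation formula has error $O(h)\rho(F^2)$, so
$$\rho(F^2)\le C\mathcal E_\rho(F)+C\rho(F^21_{B_+\cup B_-}).$$
The Poincaré inequality on the convex sets $B_\pm$ now gives (12).

By (9) and (12), $\mu(f^2)\le C\mathcal E(f)$ on a subspace of codimension two. Hence $\lambda_2\ge c$. For even $f$ we have $\bar f_+=\bar f_-$, and so
$$\operatorname{Var}_\mu f\le C\mathcal E(f)\qquad(f\text{ even}).\tag{14}$$

If $\rho(F^2)=1$, the Euclidean log-Sobolev inequality gives $\int G^2\log G^2\le h\int|\nabla G|^2+C\log\frac1h$. Combine this with $-\log\rho\le C(1+|y|^2)/h$, with $|\nabla U|^2\ge|y|^2-R^2$, and with (13). The result is $\operatorname{Ent}_\rho F^2\le C\mathcal E_\rho(F)+C/h$. Decomposing the entropy given $y$, and using (3) and Proposition 7, we obtain
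$$\operatorname{Ent}_\mu f^2\le C\mathcal E(f)+Ch^{-1}\mu(f^2).\tag{15}$$

Let $\varphi_1$ be an eigenfunction for $\lambda_1$ of definite parity. Write $f_0=f-\mu(f)=t\varphi_1+f_1$, with $f_1\perp\varphi_1$. Since $|\varphi_1|$ is even, (14) and $\lambda_2\ge c$ give
$$\operatorname{Var}|f_0|\le2t^2\operatorname{Var}|\varphi_1|+2\mu(f_1^2)\le C\mathcal E(f).$$
Rothaus' inequality states that $\operatorname{Ent}f^2\le\operatorname{Ent}(f-\mu(f))^2+2\operatorname{Var}f$. Apply it to $f$, then to $|f_0|$, and then use (15). This gives
$$\operatorname{Ent}_\mu f^2\le2\operatorname{Var}_\mu f+Ch^{-1}\mathcal E(f).$$
This inequality passes to $N=\infty$ and yields $\gamma^{-1}\le\lambda_1^{-1}+C/h$. The bound $\gamma\le\lambda_1$ always holds. ∎

## 5. Proof of Theorem 1

Let $L<2\pi$ and $a=2$. Then $E=\mathbb Re$, where $e$ is the constant function $L^{-d/2}$. Identify $E$ with $\mathbb R$ and write $x=(e,\phi)$. The minimiser $b_y$ is constant, with $b_y^3+b_y=2L^{-d/2}y$, and
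$$U_0(y)=\min_x\big[\tfrac14L^{-d}x^4-\tfrac12x^2+(x-y)^2\big].$$
So $U_0\ge-y^2$ and $U_0''(0)=-2$. The minima are $\pm y_*$, where $U_0=-L^d/4$ and $U_0''=1$. Since $U$ is even, Lemmas 10 and 11 and $|U''|\le C$ give, for all $y$,
$$U(y)\ge-\tfrac32y^2,\qquad|U'(y)+2y|\le C(h|y|+|y|^3).\tag{16}$$

We use the test function $\chi=\operatorname{erf}(x/\sqrt{2h})$ of [DLP]. By the definition of $\rho$ and Laplace's method for $\rho(0)^{-1}=\int e^{-U/h}$,
$$\mathcal E(\chi)=\tfrac2\pi\,\mu(e^{-x^2/h})=2\sqrt{h/\pi}\,\rho(0)=\frac{e^{U_1(y_*)}}{\sqrt2\,\pi}\,e^{-L^d/4h}(1+O(h)).\tag{17}$$
On constants, $H_{y_*}=4$ and $H_0=1$. On the other modes these operators equal $\kappa_k+2$ and $\kappa_k-1$. So the prefactor in (17) is $p_N$. Also $\mu(\chi)=0$, and $1-\mu(\chi^2)\le2\mu(e^{-x^2/h})^{1/2}$ is exponentially small.

The usual quasimode argument applies the generator to $\chi$. For $d=3$ this produces the Wick cube, whose variance diverges with $N$. We use a weaker norm instead.

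**Lemma 12.** For all $y$, $\ \big|\bar f'(y)-2\mu_y((e,\nabla f))\big|\le C(\sqrt h+y^2)\,\mu_y(|\nabla f|^2)^{1/2}$.

*Proof.* For $|y|\ge1$ this follows from the Poincaré inequality for $\mu_y$. Let $|y|\le1$, and work in the variable $\psi$ of Section 3. Put $\ell=(e,\psi)$ and $\beta=1+3b_y^2$, so that $He=\beta e$. Let $-\mathsf L$ be the generator of (5). Let $m$ be the spectral measure of $\ell_0=\ell-\mathbb E\ell$ for $\mathsf L$; it is supported in $[\gamma_2,\infty)$.

Lemma 10 gives $\operatorname{Var}\ell=\beta^{-1}+O(h)$ and $\mathbb E\ell=O(g)$. By (7), for $t\le T$,
$$e^{-t\mathsf L}\ell=e^{-t\beta}\ell+g\,\mathsf T_1^t\ell+O_{L^2}(h).$$
Equation (5) is invariant under $(g,\psi,\xi)\mapsto(-g,-\psi,-\xi)$, so $\mathsf T_1^t\ell$ is even. Proposition 9 then gives $\mathbb E[\ell\,\mathsf T_1^t\ell]=O(g)$. Hence
$$\int e^{-t\lambda}\,m(d\lambda)=\beta^{-1}e^{-t\beta}+O(h),\qquad0\le t\le T.$$

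Put $z(\lambda)=e^{-T\lambda/2}-e^{-T\beta/2}$. Then $\int z\,dm$ and $\int z^2dm$ are $O(h)$. On $[\gamma_2,\infty)$ we have $\lambda^{-1}=\beta^{-1}+c'z+O(z^2)$ for a bounded constant $c'$. So $\int\lambda^{-1}dm=\beta^{-2}+O(h)$. For $u=\mathsf L^{-1}\ell_0$ this gives
$$\mathbb E|\nabla_\psi u-e/\beta|^2=\int\lambda^{-1}dm-2\beta^{-1}\operatorname{Var}\ell+\beta^{-2}=O(h).$$
Finally, $\bar f'(y)=\frac2g\operatorname{Cov}(f,\ell)=2\,\mathbb E(\nabla_\phi f,\nabla_\psi u)$ and $\beta=1+O(y^2)$. ∎

Let $k(y)=\rho(y)e^{-y^2/h}$. Since $\mathbb E[e^{-y^2/h}\mid\phi]=2^{-1/2}e^{-x^2/2h}$,
$$\mathcal E(\chi,f)=\sqrt{h/\pi}\int k(y)\,2\mu_y((e,\nabla f))\,dy .$$
By (16), both $\int k'^2/\rho$ and $\int(\sqrt h+y^2)^2k^2/\rho$ are at most $Ch^{3/2}\rho(0)\le Ch\,\mathcal E(\chi)$. Use Lemma 12, the identity $\int k\bar f'=-\int k'\bar f$, and Cauchy–Schwarz. This gives
$$|\mathcal E(\chi,f)|\le C\,\mathcal E(\chi)^{1/2}\Big(h\,\mu(f^2)^{1/2}+\sqrt{h\,\mathcal E(f)}\Big).$$

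Take for $f$ the component of $\chi$ orthogonal to $\varphi_1$. Then $\mathcal E(\chi,f)=\mathcal E(f)$, and $\mu(f^2)\le C\mathcal E(f)$ by Theorem 2. Hence $\mathcal E(f)\le Ch\,\mathcal E(\chi)$. Since
$$\mathcal E(\chi)=\lambda_1\big(\mu(\chi^2)-\mu(f^2)\big)+\mathcal E(f),$$
we conclude that $\lambda_1=\mathcal E(\chi)(1+O(h))$. With (17), this proves the theorem for finite $N$.

The lower bound passes to $N=\infty$. So does the upper bound, because $\chi$ is a cylinder function independent of $N$. ∎

## 6. Proof of Theorem 3

Fix $a>2$, and enlarge $R$ so that $\{V\le\Gamma+1\}\subset\{|y|<R\}$. By Lemmas 10 and 11, for $N\ge N_1(h)$ and $|y|\le R$,
$$\rho(y)=\frac{\sqrt{\det V''(y_*)}}{2(2\pi h)^{\dim E/2}}\,e^{-V(y)/h+U_1^\infty(y_*)-U_1^\infty(y)}(1+O(h)),\tag{18}$$
and the mass outside this ball is exponentially small. All estimates below are uniform in $N\ge N_1(h)$.

**Step 1: the saddles.** Critical points of $S$ satisfy $|\phi|\le1$ by the maximum principle, and $\pm y_*$ are isolated critical points of $V$. So $\mathcal Z=P\mathcal S$ is nonempty and compact, and $\Gamma>0$. The gradient flow of $V$ carries every point of $\{V<\Gamma\}$ to $y_*$ or $-y_*$. Hence this set has exactly two components $\Omega_\pm\ni\pm y_*$.

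Let $\phi\in\mathcal S$, put $z=P\phi$, and let $e_\phi>0$ be the ground state of $S''(\phi)$. For small $t>0$, $\phi+te_\phi$ is a strict subsolution of smaller energy. The deterministic Allen–Cahn flow started there increases to a critical point, which must be $1$. Since $V(Pu)\le S(u)-S(1)$ for all $u$, we get $P(\phi+te_\phi)\in\Omega_+$. The same argument applies for $t<0$, so $z\in\overline{\Omega_+}\cap\overline{\Omega_-}$.

Consider a small sphere about $z$ in the negative spectral subspace of $V''(z)$. It lies in $\{V<\Gamma\}$. Every point of $\{V<\Gamma\}$ close to $z$ can be joined to this sphere within $\{V<\Gamma\}$: move along a direction of that subspace in which $V$ does not initially increase, and use concavity. So the sphere meets both components, and the subspace is one-dimensional.

Near $\mathcal Z$, let $-\omega_a(y)$ be the lowest eigenvalue of $V''(y)$. Let $v(y)$ be its unit eigenvector, oriented towards $\Omega_+$. For $\delta'\ll\delta\ll1$, the set
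$$\mathcal R=\{z:\operatorname{dist}(z,\mathcal Z)<\delta',\ (\nabla V(z),v(z))=0\}$$
is an analytic hypersurface with normal $v$ on $\mathcal Z$. The map $(z,t)\mapsto z+tv(z)$, for $|t|\le\delta$, gives coordinates on a tube around $\mathcal Z$. Its Jacobian $\mathcal J$ equals $1$ on $\mathcal Z$.

On each segment, $V=V(z)-\frac12\omega_a(z)t^2+O(t^3)$ is strictly concave, and the two ends lie in $\Omega_+$ and $\Omega_-$. Hence $V\ge\Gamma$ on $\mathcal R$. A point of equality is critical, so it lies in $\mathcal Z$. Define
$$\mathcal K=\sqrt{\frac h{2\pi}}\int_{\mathcal R}\sqrt{\omega_a(z)}\,\rho(z)\,dz .$$
This integral concentrates on $\mathcal Z$, and $\mathcal K=e^{-\Gamma/h+O(|\log h|)}$.

**Step 2: lower bound.** Put $k(z)=h\big(\int_{-\delta}^\delta(\rho\mathcal J)^{-1}dt\big)^{-1}$. Laplace's method in $t$ gives $\int_{\mathcal R}k\sim\mathcal K$ and $k\le h^{-C}e^{-\Gamma/h}$. By Cauchy–Schwarz on each segment, for $t\in[\delta/2,\delta]$,
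$$\int_{\mathcal R}k(z)\big(F(z+tv)-F(z-tv)\big)^2dz\le\mathcal E_\rho(F).$$

These points $z\pm tv$ and the ball $B_\pm$ lie in a fixed smooth connected domain $\Omega_\pm'\Subset\Omega_\pm$. Its unweighted Poincaré inequality and (18) give
$$\int_{\Omega'_\pm}(F-F_\pm)^2dy\le e^{(\Gamma-c)/h}\,\mathcal E_\rho(F).$$
Averaging over $t$ and using the triangle inequality, we get $\mathcal K\,(F_+-F_-)^2\le(1+o(1))\,\mathcal E_\rho(F)$.

Fix $\zeta\in C_c^\infty(E)$ equal to $\pm1$ on $B_\pm$. Applying (12) to $F-\frac12(F_++F_-)-\frac12(F_+-F_-)\zeta$ gives
$$(\operatorname{Var}_\rho F)^{1/2}\le(\tfrac12+o(1))|F_+-F_-|+C\,\mathcal E_\rho(F)^{1/2}.$$
So $4\mathcal K\operatorname{Var}_\rho F\le(1+o(1))\,\mathcal E_\rho(F)$. By (9), $\lambda_1\ge(1-2/a)^2(4-o(1))\mathcal K$.

**Step 3: upper bound.** We have $\{V\le\Gamma\}=\overline{\Omega_+}\cup\overline{\Omega_-}$. These closures meet exactly in $\mathcal Z$, because the sublevel set is locally connected at regular points.

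Let $\vartheta$ be a smooth cutoff supported in the tube and equal to $1$ on an open set $O\supset\mathcal Z$. Let $\zeta\in C_c^\infty(\{|y|<R\})$ equal $\pm1$ near the disjoint compact sets $\overline{\Omega_\pm}\setminus O$. Put
$$F=\vartheta\operatorname{erf}\big(t\sqrt{\omega_a(z)/2h}\big)+(1-\vartheta)\zeta .$$

Outside $O$ we have $|\nabla F|^2\rho\le e^{-(\Gamma+c)/h}$. Indeed, away from the two compact sets, $V\ge\Gamma+2c$. Near them, $F$ is locally constant off the support of $\vartheta$. On that support, $\pm t$ is bounded below, $|\nabla F|^2\le h^{-C}e^{-\omega_at^2/h}$, and $V+\omega_at^2\ge\Gamma+2c$.

In $O$, Laplace's method in $t$ applies, with $|\nabla t|=1$ on $\mathcal Z$. It gives $\mathcal E_\rho(F)\sim4\mathcal K$. Also $\operatorname{Var}_\rho F\to1$. The function built from $F$ in (10) is a cylinder function independent of $N$. So both bounds pass to $N=\infty$:
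$$(1-2/a)^2-o(1)\le\frac{\lambda_1}{4\mathcal K}\le1+o(1).\tag{19}$$

**Step 4: the asymptotic form.** A Laplace integral with analytic phase of minimum zero and smooth compactly supported amplitude has an asymptotic expansion in terms $h^\beta|\log h|^l$, with $\beta$ rational [AGV, Ch. 7]. By (18) and the lower bound on $\mathcal K$,
$$4\mathcal K\sim p_a\,h^{-\alpha}|\log h|^le^{-\Gamma/h}$$
for some $p_a>0$. By (19), $\alpha$ and $l$ do not depend on $a$. Letting $a\to\infty$ in (19) proves the asymptotics of $\lambda_1$, with $p=\lim p_a\in(0,\infty)$. Theorem 2 then gives $\gamma\sim\lambda_1$.

**Step 5: the constant.** Assume the manifold hypothesis. By (11), $P$ maps $\ker S''$ bijectively onto $\ker V''$. Write $\det'$ for the product of the nonzero eigenvalues. Laplace's method gives $\alpha=j/2$, $l=0$ and
$$p_a=\frac1{\pi(2\pi)^{j/2}}\int_{\mathcal Z}\omega_a(z)\Big(\frac{\det V''(y_*)}{|\det'V''(z)|}\Big)^{1/2}e^{U_1^\infty(y_*)-U_1^\infty(z)}\,dz .$$

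At a critical point put $V_t''=a-a^2P(H+t)^{-1}P$, acting on $E$. Since $H=S''+aP$,
$$\det(V_t''/a)\;\mathcal D(H+t)=e^{-a\operatorname{tr}(PA^{-1})}\,\mathcal D(S''+t).$$
For $w\in\ker S''$ we have $aH^{-1}Pw=w$, so $\frac d{dt}(Pw,V_t''Pw)\big|_{t=0}=\|w\|^2$. Hence
$$\lim_{t\to0}t^{-j}\det V_t''=\mathcal I^{-2}\det{}'V'',$$
where $\mathcal I$ is the Jacobian of $P:\mathcal S\to\mathcal Z$. Substituting, $p_a$ is the expression in Theorem 3 with $\omega_a(P\phi)$ in place of $\omega(\phi)$.

It remains to show that $\omega_a\to\omega$ uniformly on $\mathcal S$. Taking $v=e_\phi$ and $\zeta=Pe_\phi$ in (11) gives $\omega_a\ge\omega$. Conversely, let $\zeta$ be the unit eigenvector of $V''$ for $-\omega_a$, and let $v$ be the minimiser in (11). The minimum is negative and $S''\ge-\Delta-1$, so $(a-1)\|v-\zeta\|^2\le\|v\|^2$. Thus
$$\omega_a\le\omega\|v\|^2\le\omega\,\big(1+O(a^{-1/2})\big).\qquad∎$$
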